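\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}
\title{Radiation damping of solitons in the nonlinear Klein--Gordon--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\su}{\mathsf u}
\newcommand{\sa}{\mathsf a}
\newcommand{\sx}{\mathsf x}
\newcommand{\sw}{\mathsf w}
\newcommand{\ext}{{\rm ext}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\proof}{\noindent{\em Proof}\quad}
\newcommand{\myqed}{\hfill$\Box$\medskip}
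\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\begin{document}
\maketitle

\begin{abstract}
We study a stable charged soliton of the nonlinear Klein--Gordon--Maxwell system, at a small but
fixed value of the coupling constant, in an external field of strength $\ep$ which varies over
distances $1/\ep$. The Lorentz force acts on the time scale $\ep^{-1}$, whereas radiation needs a
time $\ep^{-2}$ to change the energy of the soliton appreciably. We prove that, for every $K$, the
soliton persists up to time $\ep^{-K}$ as long as its speed stays below a fixed bound, and that on
this whole interval its world line satisfies the Landau--Lifshitz equation with error $O(\ep^3)$.
In a uniform magnetic field we follow the solution for all time: up to errors which vanish with
$\ep$, the soliton radiates its kinetic energy and spirals to rest according to the classical
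synchrotron law. The main step is a polynomial bound for the linearized flow. It rests on the
almost monotonicity of the number of quanta in the perturbation, and needs no assumption on
internal modes or resonances.
\end{abstract}

\tableofcontents

\section{Statement of results}

\subsection{Introduction}

This article is about the effect of a soliton's own radiation on its motion, over times long enough
for that effect to be of order one. After an informal account of the problem, we describe the
external field in \S\ref{s:ext} and the solitons in \S\ref{s:sol}. The three main theorems are in
\S\ref{s:main}.

\subsubsection{The equations}

We work on Minkowski space with signature $(+,-,-,-)$. Greek indices run from $0$ to $3$, the
indices $k,l$ on components run from $1$ to $3$, and $\langle\cdot,\cdot\rangle$ is the real inner
product on $\mathbb C$. A complex field $\phi$ and its electromagnetic field $F=dA$ evolve, in a
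given external potential $A^\ext$, by
\begin{equation}\label{kgm}
\D^\mu\D_\mu\phi+\V'(\phi)=0,\qquad
\partial^\mu F_{\mu\nu}=J_\nu:=e\langle i\phi,\D_\nu\phi\rangle,\qquad
\D=\partial-ie\A,\quad \A=A^\ext+A .
\end{equation}
We impose the Lorenz condition $\dv A=\partial^\mu A_\mu=0$, so that $\Box A=J$. The potential $\V$
satisfies:
\begin{itemize}
\item[(H1)] $\V$ is a smooth function of $|\phi|^2$, and $\V=\frac12m^2|\phi|^2+O(|\phi|^4)$ with $m>0$.
\end{itemize}
For theorem \ref{t:damp} only, we also assume:
\begin{itemize}
\item[(H2)] $\inf\V(\phi)/|\phi|^2>0$, and $|\V'''(\phi)|\le C(1+|\phi|^{r})$ for some $r<3$.
\end{itemize}

\subsubsection{Informal statement of results}

Let $e$ be small and fixed, and let the external field have size $\ep$ and vary on the scale
$1/\ep$. The Lorentz force on a soliton is then of order $\ep$ and the radiation reaction is of
order $\ep^2$. On the time scale $\ep^{-1}$ radiation reaction is a small correction. On the
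\emph{damping time scale} $\ep^{-2}$ it can remove all the kinetic energy. We prove the following.
\begin{quote}\em
The soliton obeys the Landau--Lifshitz equation throughout the damping time scale, and indeed for
times of any polynomial length in $1/\ep$. The energy it loses goes into electromagnetic waves, and
not into internal oscillations or massive waves. In a uniform magnetic field it spirals to rest at
the synchrotron rate, and stays at rest for all later time.
\end{quote}

\subsubsection{Motivation and related work}

Long and Stuart \cite{LS} proposed these solitons as a Lorentz invariant and well-posed substitute
for a point charge, in order to understand the back reaction of a charge on itself. They derived
the Lorentz force law as $e\to0$, on the time scale of the Lorentz force, and left the
Landau--Lifshitz correction as an open problem. Miao, Yang and Yu \cite{MYY} treated a weakly coupled
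soliton moving along the lines of a constant magnetic field. For Abraham's rigid charge, which has
no internal degrees of freedom and is not Lorentz invariant, Kunze and Spohn \cite{KS} derived the
radiation reaction and compared the true and effective motions on the time scale $\ep^{-1}$; see also
\cite{Spohn}. In the same model Komech and Spohn \cite{KoS} proved relaxation in a confining
potential, without a rate. Gralla, Harte and Wald \cite{GHW} and Harte \cite{Harte} obtained the
self-force on general bodies, assuming that suitable solutions exist. Times $\ep^{-K}$ were reached by
Bambusi and Maspero \cite{BM} for a Schr\"odinger soliton in a weak potential. There the effective
dynamics is conservative, and the proof uses dispersive estimates and the absence of internal modes.
We know of no earlier result which reaches the damping time scale in a Lorentz invariant field theory.

The obstacle is stability. An energy estimate in the frame of an accelerated soliton allows
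perturbations to grow like $\exp(C\ep t)$. With this estimate, approximate solutions of arbitrarily
high order give control only for $t\lesssim\ep^{-1}\log(1/\ep)$. Dispersion is of little help,
because the external field can trap massive waves and the Coulomb field of the soliton can bind them.

We use instead the symplectic norm of the positive frequency part of the perturbation, which is the
classical analogue of the number of quanta. Acceleration can pump energy into these quanta. It cannot
create them, since a gap separates the positive and negative frequencies of the massive field, and
the emission of light can only lower their number. The symmetry modes lie inside the gap, and we
remove them by steering the reference soliton with a slow feedback, as one does for an observer in
control theory. The use of a gap is the basic idea of linear adiabatic theory \cite{Nenciu}, and
localization in time frequency was used to obtain polynomial bounds by Bourgain \cite{Bourgain}.
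Our computation of the force uses Dirac's radiation field \cite{Dirac} and Harte's renormalized
momenta \cite{Harte}.

\subsubsection{Notation}

\begin{itemize}
\item $C$ and $c_1$ denote positive constants which depend only on $\V$ and on the frequency
$\omega_0$ and speed bound $\bar u$ introduced below. Only such constants enter the smallness
condition on $e$. The constants in $O(\cdot)$ and $\lesssim$ may depend on everything except $\ep$,
$t$ and the initial perturbation.
\item $K\ge2$ fixes the time scale $\ep^{-K}$, and $N$ is a large integer depending only on $K$. We
put $R=\ep^{-1/10}$ and $\kappa=\ep^{1/100}$.
\item A quantity is \emph{negligible} if it is $O(\ep^n)$, where $n\to\infty$ as $N\to\infty$ with $K$
fixed. A function is \emph{slow} if its $k$-th time derivative is $O(\ep^k)$ for $0\le k\le n$, with
$n$ of the same kind.
\item $\psi$ is a smooth cutoff on $\R^3$, equal to $1$ for $|y|\le\frac12$ and to $0$ for $|y|\ge1$.
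The function $\zeta$ is a smooth step on $\R$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$.
\item $\cJ$ and $\cJ^*$ have norms $\|\langle y\rangle^{10}\cdot\|_{L^2}$ and
$\|\langle y\rangle^{-10}\cdot\|_{L^2}$. The operator $G$ is the retarded inverse of $\Box$. An arrow
denotes the contravariant spatial part of a current.
\end{itemize}

\subsection{The external field and scaling}\label{s:ext}

We take $A^\ext(x)=e^{-1}\sa(\ep x)$, where
\begin{itemize}
\item[(BG)] $\sa(\sx)$ is smooth, bounded together with all its derivatives, and zero for $\sx^0\le0$.
\end{itemize}
We write $F^\ext=dA^\ext$ and $\mathsf F=d\sa$. There is no smallness assumption on $\sa$, so the
motion may be fully relativistic.

\subsection{Non-topological solitons}\label{s:sol}

A soliton at rest is a solution $\phi=\exp(i\omega t)f(x)$, $A=\alpha(x)\,dt$ of \eqref{kgm} with
$A^\ext=0$, where $f$ and $\alpha$ are radial and
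\begin{equation}\label{prof}
-\triangle f+\V'(f)=(\omega-e\alpha)^2f,\qquad-\triangle\alpha=e(\omega-e\alpha)f^2 .
\end{equation}
A superscript $\circ$ will indicate the case $e=0$. As in \cite{LS} we assume:
\begin{itemize}
\item[(SOL)] For some $\omega_0\in(0,m)$ there is a positive radial Schwartz solution $f^\circ$.
\item[(KER)] $L_+=-\triangle+\V''(f^\circ)-\omega_0^2$ has no kernel on real radial functions.
\end{itemize}
The implicit function theorem then gives solutions of \eqref{prof} for $(\omega,e)$ near
$(\omega_0,0)$; see \cite{Long} and \cite[\S1.3.3]{LS}. By (H1) and elliptic regularity, $f$ is a
smooth function of $(\omega,e)$ with values in Schwartz space. It is even in $e$, and $\alpha/e$ is
a symbol of order $-1$, uniformly in $e$. The mass and charge are
\[
M(\omega)=\int\tfrac12\bigl(|\nabla f|^2+(\omega-e\alpha)^2f^2+|\nabla\alpha|^2\bigr)+\V(f),
\qquad q(\omega)=e\int(\omega-e\alpha)f^2 .
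\]
We write $M$ and $q$ for their values at $\omega_0$.

For $|u|<1$ let $\gamma=(1-|u|^2)^{-1/2}$, $\varpi=\omega/\gamma$ and $p=(u,\varpi)\in\R^4$. Let $Z$ be
the vector obtained from $y=x-ut$ by multiplying its component along $u$ by $\gamma$. The boosted
soliton has $(\phi,\D_0\phi)=\exp(i\varpi t)\Psi_p(y)$, where $\Psi_p=(U_p,\Pi_p)$ and
$U_p=\exp(-i\omega u\cdot Z)f(Z)$. Its potential and current are
\[
A_p^\mu=\gamma\alpha(Z)(1,u),\qquad j_p^\mu=\gamma e(\omega-e\alpha(Z))f(Z)^2(1,u),
\]
and $A_p=Gj_p$. The family of solitons has the eight tangent vectors
\[
X=(-\partial_1\Psi_p,-\partial_2\Psi_p,-\partial_3\Psi_p,i\Psi_p),\qquad Y=\partial_p\Psi_p .
\]
For $z=(v,w)\in H^1\times L^2$ define the symplectic form and the Hessian by
\[
\Omega(z,z')=\int\langle v,w'\rangle-\langle w,v'\rangle,\qquad
H_p^\circ(z,z)=\int|w|^2+|\nabla v|^2+\V''(U_p^\circ)(v,v)+2\langle w,u\cdot\nabla v-i\varpi v\rangle .
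\]
Our last hypothesis is the stability condition of \cite{LS}.
\begin{itemize}
\item[(POS)] $\partial_\omega(\omega\|f^\circ\|_{L^2}^2)<0$ at $\omega_0$. For $\omega$ near $\omega_0$, and
locally uniformly in $|u|<1$, the form $H_p^\circ$ is coercive on the subspace of $H^1\times L^2$ where
$\Omega(z,X^\circ)=\Omega(z,Y^\circ)=0$.
\end{itemize}
Stuart \cite{Stuart} showed that the second statement follows from the first for nondegenerate
ground states, for which $L_+$ has exactly one negative eigenvalue. An example is
$\V=\frac12m^2|\phi|^2-\frac14|\phi|^4+\frac16|\phi|^6$ with $m^2>\frac3{16}$ and $m^2-\omega_0^2$ slightly
below $\frac3{16}$. Nondegeneracy and the sign condition for it follow from \cite{LRN}. Changing $\V$ at
large amplitudes gives (H2) as well.

\subsection{The main theorems}\label{s:main}

Let $(\phi_S,A_S)$ be the soliton with frequency $\omega_0$ and velocity $u_0$ which passes through the
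origin. We consider Cauchy data which satisfy the Gauss and Lorenz constraints and, at $t=0$,
\begin{equation}\label{data}
\|\phi-\phi_S\|_{H^2}+\|\partial_t(\phi-\phi_S)\|_{H^1}+\|A-A_S\|_{L^6}+\|\partial_{t,x}(A-A_S)\|_{H^1}\le\ep^{2N}.
\end{equation}
In Lorenz gauge \eqref{kgm} is a semilinear wave system. The energy method gives a unique local
solution, which continues as long as the norm in \eqref{data} stays finite.

\subsubsection{Stability for polynomially long times}

\begin{theorem}\label{t:stab}
Assume (H1), (SOL), (KER) and (POS), and let $|u_0|<\bar u<1$. There is $e_0=e_0(\V,\omega_0,\bar u)>0$
with the following property. Let $0<e\le e_0$, let $\sa$ satisfy (BG), and let $K\ge2$. Then there is
$N$ such that, for all small $\ep$ and all data satisfying \eqref{data}, the solution exists on an
interval $[0,T_*]$ on which the following hold.
\begin{itemize}
\item[(i)] There is a smooth curve $\xi(t)$ with $\xi(0)=0$, $\dot\xi(0)=u_0$, $|\dot\xi|\le\bar u$ and
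$\ddot\xi=O(\ep)$. Either $T_*=\ep^{-K}$ or $|\dot\xi(T_*)|=\bar u$.
\item[(ii)] Up to a common phase factor depending on $(t,x)$, the functions $(\phi,\D_\mu\phi)(t)$ are
within $O(\ep)$ in $L^2$ of those of the soliton with frequency $\omega_0$, centre $\xi(t)$ and velocity
$\dot\xi(t)$. Their $L^2$ norm on $\{|x-\xi(t)|\ge R\}$ is $O(\ep^{2K})$.
\item[(iii)] There is a smooth current $j$, supported in $|x-\xi(t)|\le R$, within $O(\ep)$ of the current
of that soliton, and in uniform motion for $t\le0$, such that
\[
\|(J-j)(t)\|_{L^1\cap L^2}+\|(F-dGj)(t)\|_{L^2}=O(\ep^{2K}).
\]
\end{itemize}
\end{theorem}

\subsubsection{The equation of motion}

\begin{theorem}\label{t:LL}
Let $\su=\gamma(1,\dot\xi)$ be the four-velocity of the curve in theorem \ref{t:stab}, and $\tau$ its
proper time. Uniformly on $[0,T_*]$,
\begin{equation}\label{LL}
M\frac{d\su}{d\tau}=qF^\ext\su+\frac{q^2}{6\pi}\Bigl[\frac qM(\su^\rho\partial_\rho F^\ext)\su
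+\frac{q^2}{M^2}F^\ext F^\ext\su\Bigr]^\perp+O(\ep^3).
\end{equation}
Here $(F\su)^\mu=F^{\mu\nu}\su_\nu$, the fields are evaluated at $(t,\xi(t))$, and $\perp$ is the projection
orthogonal to $\su$. The Lorentz--Dirac equation, in which the bracket is replaced by
$d^2\su/d\tau^2$, holds with an error of the same order.
\end{theorem}

\begin{remark}\rm
In a static field, the time component of the Lorentz--Dirac equation integrates to Larmor's formula:
\[
\bigl[M\gamma+qA_0^\ext\bigr]_{t'}^{t''}=-\frac{q^2}{6\pi}\int_{t'}^{t''}
\Bigl|\frac{d\su^\mu}{d\tau}\frac{d\su_\mu}{d\tau}\Bigr|dt+O\bigl(\ep+\ep^3(t''-t')\bigr).
\]
On the damping time scale the integral can be of order one, while the error is $O(\ep)$.
\end{remark}

\subsubsection{Synchrotron damping for all time}

Consider a solenoid which is switched on and then held fixed. That is, let
$\sa=\sa_1d\sx^1+\sa_2d\sx^2$ be divergence free and independent of $\sx^3$, and also independent of
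$\sx^0$ for $\sx^0\ge1$. Let $u_0^3=0$. The solution of the Lorentz equation $M\,d\su/d\tau=qF^\ext\su$
with the initial position and velocity of the soliton is, in the variables $\sx=\ep x$, independent of
$\ep$. We assume:
\begin{itemize}
\item[(MAG)] This trajectory has speed less than $\bar u$. For $\sx^0\ge1$ it runs round a circle, with speed
$\sech\beta_0>0$, and the magnetic field is constant near the closed disc bounded by that circle.
\end{itemize}
With $F^\ext_{12}$ denoting this constant field, the damping rate is
$\beta=q^4(F^\ext_{12})^2/(6\pi M^3)$. It is a fixed multiple of $\ep^2$.

\begin{theorem}\label{t:damp}
Assume the hypotheses of theorem \ref{t:stab}, together with (H2) and (MAG). If $e_0$ is small enough and
$N$ large enough, then as $\ep\to0$, uniformly over the data \eqref{data},
\begin{gather}
\sup_{t\ge1/\ep}\;\Bigl|\,\Bigl|\frac1q\int\vec J(t,x)\,dx\Bigr|-\sech(\beta_0+\beta t)\Bigr|\longrightarrow0,\label{sync}\\
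\sup_{t\ge\ep^{-5/2}}\Bigl(\inf_{x_0}\bigl\||\phi(t)|-f(\cdot-x_0)\bigr\|_{H^1}+\|\vec J(t)\|_{L^1}\Bigr)\longrightarrow0.\label{rest}
\end{gather}
\end{theorem}

The vector $q^{-1}\int\vec J$ is the mean velocity of the charge. Thus \eqref{sync} is the classical law
$\gamma=\coth(\beta_0+\beta t)$ for a point charge in a magnetic field \cite{LL}.

\begin{remark}\rm
Under (H2) solutions exist for all time, by the energy bound and the well-posedness theory in
\cite[\S1.2.1]{LS}, which extends \cite{KM}. Our proof applies on the interval of existence and makes no
other use of this fact. Theorem \ref{t:damp} concerns the limit $\ep\to0$, uniformly in time; it does not
assert asymptotic stability at fixed $\ep$. We do not know the optimal exponent in \eqref{data}.
\end{remark}

\section{Stability: proof of theorem \ref{t:stab}}\label{s:stab}

We deduce theorem \ref{t:stab} from a construction of approximate solutions, carried out in
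\S\ref{s:mod}, and a linear estimate, proved in \S\ref{s:lin}. Put $\bar u_1=(1+\bar u)/2$ and
$\mathcal O=\{p:|u|\le\bar u_1,\ |\omega-\omega_0|\le\delta_0\}$. Here $\delta_0$ is so small that (POS) holds on
$\mathcal O$ and $q'(\omega)\neq0$ there.

\subsection{Ansatz for the solution}

Let $(\xi(t),\theta(t))$ be a curve with $p=(u,\varpi)=(\dot\xi,\dot\theta)\in\mathcal O$. We use the coordinates
$t$ and $y=x-\xi(t)$. From now on $\partial_t$ is taken at fixed $y$, so that $\partial_0=\partial_t-u\cdot\nabla$.
For a one-form $A$ we write $A_*=A_0+u^kA_k$. The radial gauge potential of $F^\ext$ about the curve is
\[
b^r_k=\int_0^1\vartheta\,y^lF^\ext_{lk}\,d\vartheta,\qquad
b^r_*=\int_0^1y^l(F^\ext_{l0}+u^kF^\ext_{lk})\,d\vartheta,
\]
where the fields are evaluated at $(t,\xi+\vartheta y)$. We replace $A^\ext$ by the gauge equivalent potential
\[
b=b^r-d\int_0^t\bigl(1-\psi(y/4R)\bigr)b_*^r\,dt' .
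\]
It vanishes for $t\le0$, equals $b^r$ for $|y|\le2R$, and satisfies
\begin{equation}\label{gauge}
b_*=\psi(y/4R)\,b_*^r,\qquad\partial_tb_k=F^\ext_{0k}+u^lF^\ext_{lk}+\partial_kb_* .
\end{equation}
The purpose of this gauge is that $b_*$ is small everywhere, which keeps the frequency gap open far from
the soliton. If $(\phi,\D_0\phi)=\exp(i\theta)\Psi$ with $\Psi=(U,\Pi)$, the equations become
$\partial_t\Psi=\mathcal F(\Psi,\A)$ and $\Box A=J(\Psi,\A)$, where $\A=b+A$ and
\begin{align*}
\mathcal F(\Psi,\A)&=\bigl(\Pi,\ \D_k\D_kU-\V'(U)\bigr)+(u^k\D_k-i\varpi+ie\A_*)\Psi,\\
J(\Psi,\A)&=e\bigl(\langle iU,\Pi\rangle,\ \langle iU,\D_kU\rangle\bigr).
\end{align*}

From now on $\Psi=(U,\Pi)$ and $j$ denote an approximate solution and its current, both supported in
$|y|\le R$. We put $B=b+Gj$, and define the residuals
\[
\cR=(\cR_1,\cR_2)=\partial_t\Psi-\mathcal F(\Psi,B),\qquad\cQ=j-J(\Psi,B).
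\]
A direct calculation gives
\begin{equation}\label{div}
\dv J(\Psi,B)=e\langle i\cR_1,\Pi\rangle+e\langle iU,\cR_2\rangle .
\end{equation}
The ansatz for the true solution is
\[
(\phi,\D_0\phi)=\exp(i\theta)(\Psi+z),\qquad z=(v,w),\qquad A=Gj+a .
\]

\subsection{Equations for the perturbations}

Let $D_k=\partial_k-ieB_k$ and $D_0=\partial_0+i\varpi-ieB_0$. Let $\cH$ be $H^1\times L^2$ with the norm
$\|z\|_\cH^2=\|v\|_{L^2}^2+\sum_k\|D_kv\|_{L^2}^2+\|w\|_{L^2}^2$, which depends on $t$. Let $\cH^*=L^2\times H^{-1}$
be its dual with respect to $\Omega$. The perturbations satisfy
\begin{equation}\label{pert}
\partial_tz=\sL z+\sB a-\cR+\mathcal N_1,\qquad\Box a=\sC z-\sD a-\cQ+\mathcal N_2,
\end{equation}
where $\mathcal N_1,\mathcal N_2$ are at least quadratic in $(z,a)$, and
\begin{align*}
\sL z&=\bigl(w,\ D_kD_kv-\V''(U)v\bigr)+(u^kD_k-i\varpi+ieB_*)z,\\
\sB a&=ie\bigl(a_0U,\ a_0\Pi-a_kD_kU-D_k(a_kU)\bigr),\\
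\sC z&=e\bigl(\langle iU,w\rangle+\langle iv,\Pi\rangle,\ \langle iU,D_kv\rangle+\langle iv,D_kU\rangle\bigr),
\qquad\sD a=(0,\ e^2|U|^2a_k).
\end{align*}
The Hamiltonian structure is expressed by the two identities
\begin{equation}\label{ham}
\Omega(\sL z,z')=H(z,z'),\qquad\Omega(\sB a,z)=\int a^\mu(\sC z)_\mu\,dy,
\end{equation}
where $H$ is the symmetric form with
\[
H(z,z)=\int|w|^2+\sum_k|D_kv|^2+\V''(U)(v,v)+2\bigl\langle w,\ u^kD_kv-i(\varpi-eB_*)v\bigr\rangle .
\]

\subsection{Results from modulation theory}

Let $\mathcal A(t,\xi,p)$ be the vector field of the next proposition. Suppose that $F^\ext$ vanishes for
$t\ge T'$, where $T'\le2\ep^{-K}$. We call a curve defined on $\R$, with $p(t)\in\mathcal O$, \emph{admissible} if
\begin{equation}\label{ode}
\dot p=\mathcal A(t,\xi,p)+c(t),
\end{equation}
where $c$ is smooth and supported in $[0,T']$, and $c^{(k)}=O(\kappa^k\ep^N)$ for every $k$. Then $p$ is slow,
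and it is constant outside $[0,T']$.

\begin{proposition}\label{p:app}
For small $e$ and every $N$ there are
\[
\mathcal A=\sum_{k=1}^{2N}\ep^k\mathcal A^{(k)},\qquad
(\Psi,j)=\psi(y/R)\Bigl((\Psi_p,j_p)+\sum_{k=1}^{2N}\ep^k(\Psi^{(k)},j^{(k)})\Bigr).
\]
The coefficients are smooth in $p$, Schwartz in $y$, and polynomial, without constant term, in $\mathsf F$ and
its derivatives at $(\ep t,\ep\xi)$. Along any admissible curve the following hold.
\begin{itemize}
\item[(a)] For some $n$ depending on $N$,
\[
\|\cR-Yc\|_\cH+\|\cQ\|_\cJ\le Ce^2|c|+O\Bigl(\ep|c|+\sum_{k=1}^n|c^{(k)}|+\ep^{2N}\Bigr).
\]
Every Schwartz seminorm of $\partial_t^l(\cR,\cQ)$ is $O(\ep^{2N}+\sum_{k=0}^{n+l}|c^{(k)}|)$.
\item[(b)] $\ep^{-1}\partial_tB$ is slow, uniformly in $y$, and $dB$ is bounded with its first derivatives. Moreover
$|eB_*|\le Ce^2+O(\ep R)$ and $B_k=O(\ep^{-K})$ everywhere, and $B-A_p=O(\ep R)$ for $|y|\le2R$.
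\end{itemize}
\end{proposition}

We shall see in \S\ref{s:frozen} that $\Omega$ is nondegenerate on the span of $X$ and $Y$. Let
$\ell z\in\R^4$ be the coefficient of $X$ in the $\Omega$-orthogonal projection of $z$ onto this span. Thus
$\ell X=I$ and $\ell Y=0$. Along a curve, $Y$ and the test functions which define $\ell$ are always multiplied by
$\psi(y/R)$; this introduces only negligible errors.

\subsection{The main growth estimate}

Fix $\varphi\in C_c^\infty(\frac18,\frac14)$ with $\varphi\ge0$ and $\int\varphi=1$, and put
\[
\cK(s)=(2\kappa s+\kappa^2)\int\varphi(r)\exp(-sr/\kappa)\,dr .
\]
The operator $\cK(\partial_t)$ is convolution with a smooth kernel supported in $[1/8\kappa,1/4\kappa]$. For
$\operatorname{Re}s\ge0$ the integral differs from $1$ by at most $|s|/4\kappa$. Hence
\begin{equation}\label{K}
|s^2+\cK(s)|\ge\tfrac12|s+\kappa|^2,\qquad|s^k\cK(s)|\le C_k\kappa^{k+2}\quad(k\ge0),
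\end{equation}
with absolute constants $C_k$.

\begin{theorem}[Main growth estimate]\label{t:lin}
Let $e$ be small, let $N$ be large depending on $K$, and fix an admissible curve and $T\le\ep^{-K}$. Suppose that
$z\in C((-\infty,T];\cH)$ and $h\in L^2((-\infty,T];\cJ)$ vanish for $t\le0$, and that on $[0,T]$
\begin{equation}\label{lin}
\partial_tz=\sL z+\sB Gh-Y\hat c+g,\qquad h=\sC z-\sD Gh+g',\qquad\hat c=\cK(\partial_t)\ell z,
\end{equation}
where $g'$ is supported in $|y|\le R$. Put $\mathcal G=\|g\|_{L^2\cH}+\|g'\|_{L^2\cJ}$, with all time norms taken
over $[0,T]$. Then
\[
\|z\|_{L^2\cH}+\|h\|_{L^2\cJ}\lesssim\ep^{-3K-1}\mathcal G,\qquad\|\hat c\|_{L^2}\le C\mathcal G,\qquad
\|\hat c^{(k)}\|_{L^2}\lesssim\kappa\mathcal G\quad(k\ge1).
\]
\end{theorem}

\subsection{Completion of the proof of theorem \ref{t:stab}}

\subsubsection{Choice of the curve}\label{s:curve}

For $t\le0$ let the curve be that of $(\phi_S,A_S)$. For $t\ge0$ define it by \eqref{ode} with
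\[
c=\cK(\partial_t)\,\ell(\zeta z).
\]
The function $z(t)$ depends only on the true solution and on the curve up to time $t$, and $\cK(\partial_t)$ has a
positive delay. So the curve is obtained by solving an ordinary differential equation on successive intervals of
length $1/8\kappa$. Put
\[
W(t)=\|z\|_\cH+\sum_k\|D_kz\|_\cH+\|\partial_{t,x}a\|_{H^1}.
\]
By the Sobolev and diamagnetic inequalities, $W$ controls $v$ and $a$ in $L^\infty$, and $D_kv$ and $w$ in $L^6$. On
$[0,1]$ we have $c=0$, and the local theory gives $W=O(\ep^{2N})$. Let $T\le\ep^{-K}$ be a time such that
\begin{equation}\label{boot}
W\le\ep^N,\qquad|u|\le\bar u,\qquad|\omega-\omega_0|\le\delta_0/2\qquad\text{on }[0,T].
\end{equation}

We extend the curve from $(-\infty,T]$ to an admissible one. Replace $\ell(\zeta z)$ by zero for $t>T$, and replace
$\sa$ by
\[
\sa+\zeta\bigl((\sx^0-\ep T)/\delta_1\bigr)(\bar\sa-\sa),\qquad\bar\sa=\sa(\ep T,\ep\xi(T)).
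\]
Nothing changes for $t\le T$. The new field vanishes for $t\ge T'=T+\delta_1/\ep$. Along the curve it is $O(\ep)$
uniformly in $\delta_1$, since there $\sa-\bar\sa=O(\delta_1)$. So $p$ changes by $O(\delta_1)+o(1)$ after time $T$, and
stays in $\mathcal O$ if $\delta_1$ is small and fixed. The required bounds on $c$ follow from \eqref{boot}.

\subsubsection{The estimate in the energy norm}

By \eqref{boot}, $\|\mathcal N_1\|_\cH+\|\mathcal N_2\|_{H^1\cap L^1}\lesssim\ep^{2N}$. Let $a'$ solve
$\Box a'=(1-\zeta)\sC z+\mathcal N_2$ with the same Cauchy data as $a$. Then
$\|\partial_{t,x}a'\|_{H^1}\lesssim\ep^{2N-K}$. Moreover $a=a'+Gh$, where $h=\zeta\sC z-\sD a-\cQ$ for $t>0$ and $h=0$ for
$t\le0$. The pair $(\zeta z,h)$ solves \eqref{lin} with $\hat c=c$ and $g'=-\cQ-\sD a'$. The source $g$ is
$O(\ep^{2N})$ for $t\le1$, and for $t\ge1$
\[
g=\sB a'-(\cR-Yc)+\mathcal N_1 .
\]
Proposition \ref{p:app}(a) and theorem \ref{t:lin} give
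\[
\mathcal G\le\bigl(Ce^2+O(\kappa)\bigr)\mathcal G+O(\ep^{2N-2K}).
\]
For small $e$ the first term is absorbed. Call a quantity \emph{controlled} if it is $O(\ep^{2N-nK})$ with an
absolute constant $n$. We have shown that $\|z\|_{L^2\cH}$, $\|h\|_{L^2\cJ}$ and the norms $\|c^{(k)}\|_{L^2}$ are
controlled. Hence so are the residuals and their derivatives.

\subsubsection{Higher derivatives}

The energy inequality for $\Box$ shows that $\sup_t\|\partial_{t,x}a\|_{L^2}$ is controlled. The Lorenz condition
gives $\dv a=-G\dv j$, so $\sup_t\|\dv a\|_{H^1}$ is controlled, by \eqref{div}. Next,
$D_0v=w+iea_0(U+v)-\cR_1$, and
\[
D^\mu D_\mu v=\V'(U)-\V'(U+v)+\bigl(ie\dv a+2iea^\mu D_\mu+e^2a^\mu a_\mu\bigr)(U+v)-\cR_2-D_0\cR_1 .
\]
The terms on the right which are linear in $a$ contain no derivative of $a$ other than $\dv a$. So the right side
and its derivatives $D_k$ are controlled in $L^1_tL^2_y$. Apply the energy inequality for $D^\mu D_\mu+1$ first to $v$
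and then to $D_kv$. Since $dB$ and its derivatives are bounded, the curvature terms at each stage involve only
norms which are already controlled. Thus $\sup_t(\|z\|_\cH+\sum_k\|D_kz\|_\cH)$ is controlled. The second equation of
\eqref{pert} now controls $\sup_t\|\partial_{t,x}a\|_{H^1}$. If $N$ is large, it follows that $W\le\frac12\ep^N$ on $[0,T]$.

Finally, by \eqref{div} the charge $\int J_0(\Psi,B)\,dy$ is constant up to a negligible error. It equals
$q(\omega(t))+O(\ep)$, so $\omega(t)=\omega_0+O(\ep)$. By continuity, \eqref{boot} therefore persists until $t=\ep^{-K}$ or
$|u|=\bar u$. Statements (i)--(iii) follow from $W\le\ep^N$ and the form of $(\Psi,j)$. \myqed

\section{Modulation theory}\label{s:mod}

\subsection{The frozen problem}\label{s:frozen}

Fix $p\in\mathcal O$, and let $\sL_p,\sB_p,\sC_p,\sD_p$ be the operators above for the exact soliton, with no external
field. Let $G_p(s)$ describe the action of $G$ on currents $\exp(st)h(y)$, where $y=x-ut$. Put
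\[
\cP_p(s)(z,h)=\bigl((s-\sL_p)z-\sB_pG_p(s)h,\ \ h-\sC_pz+\sD_pG_p(s)h\bigr).
\]
By lemma \ref{l:G}, for $\operatorname{Re}s\ge0$ this is a $C^2$ family of bounded maps
$\cH\times\cJ\to\cH^*\times\cJ$. It differs from $((s-\sL_p^\circ)z,h)$ by an operator of norm at most $Ce$.

Let $\mathbf X$ and $\mathbf Y$ be the vectors $X$ and $Y$, each paired with the corresponding variation of $j_p$.
Differentiating the family of solitons shows that $\mathbf X$ and $\mathbf Y+t\mathbf X$ solve the linearized equations.
That is, $\cP_p(0)\mathbf X=0$ and $\cP_p(0)\mathbf Y+\cP_p'(0)\mathbf X=0$. By Taylor's formula,
\begin{equation}\label{jordan}
\cP_p(s)(\mathbf X+s\mathbf Y)=s^2\rho(s),\qquad\|\rho(s)-(Y,0)\|\le Ce^2 .
\end{equation}
At $e=0$ we have $\sL_p^\circ X^\circ=0$ and $\sL_p^\circ Y^\circ=X^\circ$. In particular the eight vectors are independent,
and their span $\mathcal T$ is invariant under $\sL^\circ_p$. If $z\in\mathcal T$ is $\Omega$-orthogonal to $\mathcal T$, then
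$H_p^\circ(z,z)=\Omega(\sL_p^\circ z,z)=0$, so $z=0$ by (POS). Thus $\Omega$ is nondegenerate on $\mathcal T$, and this persists
for small $e$.

\begin{lemma}\label{l:frozen}
There is $\lambda_0>0$ such that the following hold for small $e$, $p\in\mathcal O$, $\operatorname{Re}s\ge0$ and $|s|\le6\lambda_0$.
\begin{itemize}
\item[(a)] If $\|\rho-(Y,0)\|\le Ce^2$, the map $(z,h,\mathsf c)\mapsto\cP_p(s)(z,h)+\rho\,\mathsf c$, restricted to $\ell z=0$,
is an isomorphism onto $\cH^*\times\cJ$. Its inverse has norm at most $C$.
\item[(b)] $\|(z,h)\|_{\cH\times\cJ}\le C\kappa^{-2}\bigl\|\cP_p(s)(z,h)+(Y,0)\cK(s)\ell z\bigr\|_{\cH^*\times\cJ}$.
\end{itemize}
\end{lemma}

\proof (a) By perturbation it suffices to take $e=0$ and $s=0$. Split $\cH$ and $\cH^*$ into $\mathcal T$ and its
$\Omega$-orthogonal complement. By (POS) and the Lax--Milgram lemma, $\sL_p^\circ$ is an isomorphism between the two
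complements. On what remains the map is $(Y^\circ\mathsf c',\mathsf c)\mapsto-X^\circ\mathsf c'+Y^\circ\mathsf c$, which is an
isomorphism onto $\mathcal T$.

(b) Write $(z,h)=(\mathbf X+s\mathbf Y)\ell z+\mathbf z'$, so that $\ell$ vanishes on $\mathbf z'$. Let $\mathbf g$ be the vector on the
right of (b). By \eqref{jordan},
\[
\cP_p(s)\mathbf z'+\rho(s)\bigl(s^2+\cK(s)\bigr)\ell z=\mathbf g+\bigl(\rho(s)-(Y,0)\bigr)\cK(s)\ell z .
\]
Apply (a). By \eqref{K} we have $|\cK|\le C|s^2+\cK|$, so the last term can be absorbed. This gives
$\|\mathbf z'\|+|s+\kappa|^2|\ell z|\le C\|\mathbf g\|$. \myqed

\subsection{Proof of proposition \ref{p:app}}

\subsubsection{Expansion of the residuals}

At first we omit the cutoff and use $b^r$ in place of $b$. Let $u^{\rm av}(t,r)$ be the mean of $u$ over $[t-r,t]$.
Kirchhoff's formula reads
\begin{equation}\label{kirch}
Gj(t,y)=\frac1{4\pi}\int_0^\infty\!\!\int_{S^2}j\bigl(t-r,\ y+ru^{\rm av}(t,r)+rn\bigr)\,r\,dn\,dr .
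\end{equation}
Replace $r$ by $\vartheta r$ in the first argument of $j$ and inside $u^{\rm av}$, and expand in powers of $\vartheta$. Since
$|u^{\rm av}|\le\bar u_1<1$, the integrands decay rapidly for $r\gg|y|$. So each term is smooth in $y$, with polynomial
growth. On an admissible curve each time derivative gains a factor $O(\kappa)$. The remainder of order $200N$ is
therefore $O(\ep^{2N})$ times a power of $\langle y\rangle$, and the same holds for its derivatives. Expand also $b^r$ and
$\V'$ in powers of $\ep$.

In $\cR$ and $\cQ$ every potential multiplies a Schwartz function. Hence, up to $O(\ep^{2N})$, the pair $(\cR,\cQ)$ is a
polynomial in $\ep$, in $\mathsf F$ and its derivatives, and in $\dot p,\ddot p,\dots$, with coefficients which are smooth in
$p$ and Schwartz in $y$. The constant term vanishes, because the solitons are solutions. Let $\rho_p$ be the coefficient
of the monomial $\dot p$. It is the sum of $(Y,0)$ and of terms in which $\sB_p$ or $\sD_p$ acts on a potential generated
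by derivatives of $j_p$. So $\|\rho_p-(Y,0)\|\le Ce^2$.

\subsubsection{Solution order by order}

Substitute $\dot p=\mathcal A+c$. The terms which contain $c$ add up to $\rho_pc+O(\ep|c|+\sum_{k\ge1}|c^{(k)}|)$. In the
other terms each time derivative supplies a factor $\ep$, so the coefficient of $\ep^k$ has the form
\[
\cP_p(0)(\Psi^{(k)},j^{(k)})+\rho_p\mathcal A^{(k)}+\mathbf g^{(k)} .
\]
Here $\mathbf g^{(k)}$ is determined by the coefficients of lower order. It is Schwartz in $y$, and polynomial without
constant term in $\mathsf F$ and its derivatives. Lemma \ref{l:frozen}(a) lets us make this expression vanish, for
$k=1,\dots,2N$ in turn, with coefficients which are smooth in $p$.

These coefficients are Schwartz functions. Indeed, $\sL_p$ is the sum of an invertible elliptic system with constant
coefficients (invertible because $|\omega|<m$) and of lower order terms with coefficients $O(\langle y\rangle^{-1})$. The
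operator $G_p(0)$ inverts the elliptic operator $-\triangle+(u\cdot\nabla)^2$, and $\sB_p,\sC_p,\sD_p$ have Schwartz
coefficients. So each use of the equations gains a derivative and a power of $\langle y\rangle$.

Inserting the cutoff changes the residuals by $O(\ep^n)$ for every $n$. They are then supported in $|y|\le R$, where
$b=b^r$. This proves (a). Part (b) follows from \eqref{gauge} and lemma \ref{l:G}(c). \myqed

\section{The Landau--Lifshitz equation: proof of theorem \ref{t:LL}}\label{s:LL}

Fix $t_0\le T_*$, and use the admissible curve of \S\ref{s:curve} with $T=t_0$. It agrees with the actual curve up to
time $t_0$, and it is in uniform motion after time $t_0+O(1/\ep)$. Only the approximate solution appears in this
section, and we suppress negligible errors. We write $O^*(\ep^k)$ for $\ep^k$ times a slow function.

Split $G=G_S+G_R$ into the half sum and the half difference of the retarded and advanced inverses of $\Box$. Put
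$F^R=dG_Rj$ and $\hat F=F^\ext+F^R$.

\subsection{The renormalized momenta}

The stress tensor of the matter field,
$T_{\mu\nu}=\langle D_\mu U,D_\nu U\rangle-\eta_{\mu\nu}(\frac12\langle D^\rho U,D_\rho U\rangle-\V(U))$, satisfies
$\partial^\mu T_{\mu\nu}=(\hat F+dG_Sj)_{\nu\mu}j^\mu$. Let $\Xi$ be a Killing field of Minkowski space, and write
$(a,j)=\int a^\mu j_\mu\,d^4x$. Following \cite{Harte}, define
\[
\mathsf P_\Xi[\chi]=\int\partial_\mu\chi\,\bigl(T^{\mu\nu}\Xi_\nu+j^\mu\,\Xi^\nu(G_Sj)_\nu\bigr)d^4x
+\tfrac12\bigl([\chi,\mathcal L_\Xi G_S]j,\ j\bigr).
\]
The Lie derivative $\mathcal L_\Xi$ is antisymmetric, and it commutes with the symmetric operator $G_S$. So if $\chi$ has
compact support in time, the last term equals $(\mathcal L_\Xi G_Sj,\chi j)$. Cartan's formula and $\dv j=0$ then give
\begin{equation}\label{bal}
\mathsf P_\Xi[\chi]=-\int\chi\,\Xi^\mu\hat F_{\mu\nu}j^\nu\,d^4x .
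\end{equation}
Now let $\chi=\chi(t)$. We have $[\chi,\mathcal L_\Xi G_S]=-\Xi^0\chi'G_S+\mathcal L_\Xi[\chi,G_S]$, and
$\chi(t)-\chi(t-r)=\int_0^r\chi'(t-r')\,dr'$. Therefore $\mathsf P_\Xi[\chi]=\int\chi'(t)\mathsf P_\Xi(t)\,dt$. Here
$\mathsf P_\Xi(t)$ is the sum of integrals at time $t$ and of an integral over light-like separated pairs of points of the
world tube, one on each side of time $t$. Since $\mathsf P_\Xi(t)$ is linear in $\Xi$, we can write
\[
\mathsf P_\Xi(t)=P^\mu\,\Xi_\mu(t,\xi(t))+\tfrac12S^{\mu\nu}\partial_\mu\Xi_\nu
\]
with $S$ antisymmetric. With $V=(1,u)$ and $y^0=0$, equation \eqref{bal} says that
\begin{equation}\label{PS}
\dot P^\mu=\int\hat F^{\mu\rho}j_\rho\,dy,\qquad
V^\mu P^\nu-V^\nu P^\mu+\dot S^{\mu\nu}=\int(y^\mu\hat F^{\nu\rho}-y^\nu\hat F^{\mu\rho})j_\rho\,dy .
\end{equation}

For an exact soliton $\hat F=0$. By \eqref{bal}, $\mathsf P_\Xi[\chi]$ then takes the same value for all smooth steps $\chi$
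across spacelike hyperplanes, so we may compute it in the rest frame. For $\Xi=\partial_0$ it equals
$\int T^{00}+\frac12j^0\alpha=M(\omega)$. For spatial translations, and for rotations and boosts about the centre, it
vanishes by spherical symmetry. Thus
\begin{equation}\label{free}
P=M(\omega)\su,\qquad S=0\qquad\text{for an exact soliton.}
\end{equation}
In general, the expansion used for \eqref{kirch} shows that $P$ and $S$ differ by $O^*(\ep)$ from their values for the
soliton with parameter $p(t)$.

\subsection{The radiation field}

For a source $g(t)\delta(x-\xi(t))$ with $g$ slow, $G_R$ produces $\ep$ times a function of $\sx=\ep x$ which is smooth near
the world line, uniformly in $\ep$. To see this, apply the Morse lemma to the squared interval from $\sx$ to a variable
point of the rescaled world line. The retarded and advanced points then have coordinates $\mp\varrho$, with $\varrho^2$ smooth
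in $\sx$. The potential takes the form $(\Phi(\sx,-\varrho)-\Phi(\sx,\varrho))/\varrho$ with $\Phi$ smooth, and this is a smooth
function of $\sx$ and $\varrho^2$.

The current $j$ is a superposition of such sources, translated by vectors $y'$. Since $j_p$ is even in $y$, and $j$ is
conserved,
\begin{equation}\label{mom}
\int y^kj^\mu\,dy=O^*(\ep),\qquad\int j^\mu\,dy=qV^\mu+\frac d{dt}\int y^\mu j^0\,dy=qV^\mu+O^*(\ep^2).
\end{equation}
Expanding in $\ep(y-y')$, we obtain $F^R=F^R_{\rm pt}+O^*(\ep^3\langle y\rangle)$ for $|y|\le R$. Here
$F^R_{\rm pt}=O^*(\ep^2)$ is the radiation field of a point charge $q$, evaluated on its world line. Dirac's formula
\cite{Dirac} states that
\begin{equation}\label{dirac}
F^R_{\rm pt}\su=\frac q{6\pi}\Bigl[\frac{d^2\su}{d\tau^2}\Bigr]^\perp .
\end{equation}

\subsection{Completion of the proof}

Expand $F^\ext$ about $y=0$ in \eqref{PS}, and use \eqref{mom} and $S=O^*(\ep)$. The second equation gives
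$P=\hat M\su+O^*(\ep^2)$, where $\hat M=P^\mu\su_\mu$. The first then gives
\[
\frac d{d\tau}(\hat M\su)=q(F^\ext+F^R_{\rm pt})\su+O^*(\ep^3).
\]
Contracting with $\su$, we find $d\hat M/d\tau=O^*(\ep^3)$. At time $t_0+O(1/\ep)$ the approximate solution is a free soliton
of charge $q$, hence of frequency $\omega_0$. There $\hat M=M$, by \eqref{free}. So $\hat M=M+O^*(\ep^2)$ near $t_0$.

Together with \eqref{dirac}, this is the Lorentz--Dirac equation at time $t_0$, with error $O^*(\ep^3)$. In particular
$M\,d\su/d\tau=qF^\ext\su+O^*(\ep^2)$. Differentiating this once and substituting in \eqref{dirac} gives \eqref{LL}. All
constants are independent of $t_0$. \myqed

\section{Proof of the main growth estimate}\label{s:lin}

In this section $\|\cdot\|$ is the norm of $L^2(\R;\cH)$ for $z$ and $g$, of $L^2(\R;\cJ)$ for currents, and of $L^2(\R)$ for
$c$. The norm $\|\cdot\|_*$ is that of $L^2(\R;\cH^*)$ or $L^2(\R;\cJ^*)$. We write $c$ for $\hat c$.

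To take Fourier transforms in $t$ we complexify all spaces with a new imaginary unit $\iota$, which commutes with $i$. The
forms $\Omega$, $H$ and $(\cdot,\cdot)$ are extended so as to be conjugate linear in the second argument. Then $H(z,z)$ is real
and $\Omega(z,z)$ is imaginary. A function of $\lambda$ acts as the Fourier multiplier with $\lambda=-\iota\partial_t$. The
\emph{spectrum} of a function is the support of its Fourier transform in $t$. We fix a smooth, positive, even function
$\Gamma(\lambda)$ which equals $|\lambda|^{-1/2}$ for $|\lambda|\ge\lambda_0$.

\subsection{Reduction to an a priori estimate}

Multiply the unknowns by $\exp(-\sigma t)$, and let $G_\sigma$ be the conjugate of $G$ by this factor. By lemma \ref{l:G},
$1+\sD G_\sigma$ is invertible by a Neumann series. Subtracting $(1+\sD G_\sigma)^{-1}g'$ from $h$, we may suppose that $g'=0$.
The system becomes $\cP(z,h)=(g,0)$, where
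\begin{equation}\label{sys}
\cP(z,h)=\bigl((\partial_t+\sigma-\sL)z-\sB G_\sigma h+Yc,\ \ h-\sC z+\sD G_\sigma h\bigr),\qquad c=\cK(\partial_t+\sigma)\ell z .
\end{equation}
Note that $h$ is supported in $|y|\le R$, and $\|h\|\le Ce\|z\|$.

\begin{proposition}\label{p:apriori}
Let $\sigma\ge\ep^K$. Every real solution with $z,g\in L^2(\R;\cH)$ satisfies $\|z\|\lesssim\ep^{-3K-1}\|g\|$. If
$\sigma\le\lambda_0$, then also $\|c\|\le C\|g\|$ and $\|(\partial_t+\sigma)^kc\|\lesssim\kappa\|g\|$ for $k\ge1$.
\end{proposition}

\noindent{\em Proof of theorem \ref{t:lin}, assuming proposition \ref{p:apriori}.}\quad
Eliminate $h$. The resulting operator on $L^2(\R;\cH)$ is $\partial_t+\sigma-\sL$ plus a causal operator which is uniformly
bounded and norm continuous in $\sigma$. For large $\sigma$ it has a causal inverse, by the energy inequality. By the a priori
bound and the method of continuity, it has an inverse for all $\sigma\ge\ep^K$. This inverse is again causal, since it is
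reached by finitely many Neumann series of causal operators. Take $\sigma=\ep^K$ and extend the sources by zero outside
$[0,T]$. By uniqueness for the initial value problem, the inverse gives $\exp(-\sigma t)z$ on $[0,T]$. On this interval the
weight lies between $1/3$ and $1$. \myqed

The rest of the section proves the proposition. Put $\eta=\ep^{3K+2}$, and take $N$ so large that all negligible quantities
below are $O(\eta)$.

\subsection{Coercivity}

Let $\psi_1(y/R)^2+\psi_2(y/R)^2=1$, with $\psi_1(y/R)=1$ for $|y|\le R$ and $\psi_1(y/R)=0$ for $|y|\ge2R$. We have
\[
|u^kD_kv-i\varpi v|^2\le\bigl(|u|^2+\varpi^2/m^2\bigr)\Bigl(\sum_k|D_kv|^2+m^2|v|^2\Bigr),
\]
and $|u|^2+\varpi^2/m^2<1$ on $\mathcal O$. Since $eB_*$ is small everywhere,
\begin{equation}\label{far}
H(z,z)\ge c_1\|z\|_\cH^2\qquad\text{if $z$ is supported in }|y|\ge R .
\end{equation}
We decrease $\lambda_0$, if necessary, so that $10\lambda_0\le c_1$ for this constant. The choice of $\lambda_0$ is made before that
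of $e$.

\begin{lemma}\label{l:coer}
Let $(\partial_t+\sigma-\sL)z=\tilde g$. Suppose that $\sigma\ge\lambda_0$, or that $z$ has spectrum in $[\lambda_0,\infty)$. Then
\[
\|z\|^2\le C\int H(z,z)\,dt+C\|\tilde g\|_*^2 .
\]
\end{lemma}

\proof On $|y|\le2R$ the coefficients of $H$ differ from those of $H_p^\circ$ by at most $Ce^2+O(\ep R)$. Apply (POS) to
$\psi_1z$ and \eqref{far} to $\psi_2z$. The localization error is $O(1/R)\|z\|_\cH^2$, so
\[
\|z\|_\cH^2\le CH(z,z)+C|m_X|^2+C|m_Y|^2,
\]
where $m_X=\Omega(z,\psi(y/R)X^\circ)$ and $m_Y=\Omega(z,\psi(y/R)Y^\circ)$. Use the symmetry of $H$ and the relations
$\sL_p^\circ X^\circ=0$ and $\sL_p^\circ Y^\circ=X^\circ$. They show that $(\partial_t+\sigma)m_X$ and $(\partial_t+\sigma)m_Y+m_X$ are
bounded in $L^2$ by
\[
C\|\tilde g\|_*+\bigl(Ce^2+O(\ep R)\bigr)\|z\| .
\]
If $\sigma\ge\lambda_0$, then $\partial_t+\sigma$ has an inverse of norm at most $1/\lambda_0$. In the other case we invert it on
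$\lambda\ge\lambda_0/2$; the remaining parts of $m_X$ and $m_Y$ are $O(\ep)\|z\|$, because $X^\circ$ and $Y^\circ$ are slow. In both cases
$m_X$ and $m_Y$ obey the displayed bound with a larger $C$, and the multiple of $\|z\|$ can be absorbed. \myqed

This settles the case $\sigma\ge\lambda_0$ of the proposition. Indeed, $\tilde g=g+\sB G_\sigma h-Yc$ satisfies
$\|\tilde g\|\le\|g\|+(Ce^2+O(\kappa^2))\|z\|$. The energy identity is
\[
2\sigma\int H(z,z)\,dt=\int(\partial_tH)(z,z)\,dt+2\int H(z,\tilde g)\,dt,
\]
with $\partial_tH=O(\ep)$. So lemma \ref{l:coer} gives $\|z\|\le C\|g\|$. From now on $\ep^K\le\sigma\le\lambda_0$.

\subsection{Low frequencies}

\begin{lemma}\label{l:low}
Suppose that $\mathbf z=(z,h)$ has spectrum in $[-4\lambda_0,4\lambda_0]$ and that $h$ is supported in $|y|\le R$. Then
$\|\mathbf z\|\le C\kappa^{-2}\|\cP\mathbf z\|_{L^2(\cH^*\times\cJ)}$.
\end{lemma}

\proof The commutators of $\psi_1$ and $\psi_2$ with $\sL$ are $O(1/R)$ as maps $\cH\to\cH^*$. All the other terms of $\cP$, apart
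from $\partial_t+\sigma$, involve only the region $|y|\le R$. Pair the equation for $\psi_2z$ with $\psi_2z$ using $\Omega$. Since
$|\sigma+\iota\lambda|\le5\lambda_0$ on the spectrum, \eqref{far} gives
\[
\|\psi_2z\|\le C\|\cP\mathbf z\|+O(1/R)\|z\| .
\]
For the inner part, choose a real Schwartz function $\Phi$ with compact spectrum and $\int\Phi^2=1$. Multiply $(\psi_1z,h)$ by
$\Phi((t-t_0)/R)$, and freeze all coefficients at $p(t_0)$. By lemma \ref{l:G}(a), the commutator of this factor with $\cP$ is
$O(1/R)$. By proposition \ref{p:app}(b) and lemma \ref{l:G}(b), freezing changes the operator at time $t$ by
$O(\ep(R+|t-t_0|))$. Take the Fourier transform in $t$ and apply lemma \ref{l:frozen}(b). Then square, and integrate with
respect to $dt_0/R$. The rapid decay of $\Phi$ and of the memory kernels gives
\[
\|(\psi_1z,h)\|\le C\kappa^{-2}\|\cP\mathbf z\|+\kappa^{-2}O(R^{-1}+\ep R)\|\mathbf z\| .
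\]
The last coefficient tends to zero with $\ep$. \myqed

Return to the solution $\mathbf z=(z,h)$ of $\cP\mathbf z=(g,0)$. Choose cutoffs $\chi_1,\dots,\chi_n$ with values in $[0,1]$ and
support in $[-4\lambda_0,4\lambda_0]$, such that $\chi_1=1$ on $[-3\lambda_0,3\lambda_0]$ and $\chi_{l+1}=1$ near the support of $\chi_l$. By
lemma \ref{l:cut}, $[\cP,\chi_l]\mathbf z$ is $O(\ep^{1/2})\|\chi_{l+1}\mathbf z\|$, plus a negligible multiple of $\|z\|$. Apply lemma
\ref{l:low} to each $\chi_l\mathbf z$ and iterate, with $n$ large. Since $\kappa^{-2}\ep^{1/2}\le\ep^{1/3}$, we obtain
\begin{equation}\label{low}
\|\chi_1\mathbf z\|\le C\kappa^{-2}\|g\|+O(\eta)\|z\| .
\end{equation}
For $|\lambda|\ge\lambda_0$ the symbol $s^k\cK(s)$ is smaller than any power of $\ep$. So \eqref{K}, \eqref{low} and lemma \ref{l:cut} give
\begin{equation}\label{cb}
\|c\|\le C\|g\|+O(\eta)\|z\|,\qquad\|(\partial_t+\sigma)^kc\|\lesssim\kappa\|g\|+\eta\|z\|\quad(k\ge1).
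\end{equation}
We put
\[
\delta=\kappa^{-2}\|g\|+\eta\|z\| .
\]

\subsection{The number of quanta}

Let $\chi_+$ be a smooth cutoff, equal to $0$ for $\lambda\le\lambda_0$ and to $1$ for $\lambda\ge2\lambda_0$. Put
$(z_+,h_+)=\chi_+(z,h)$. Since $\chi_+$ is locally constant on the support of $1-\chi_1$, lemma \ref{l:cut} shows that
$[\cP,\chi_+](1-\chi_1)$ is negligible. By \eqref{low} and \eqref{cb},
\begin{equation}\label{plus}
(\partial_t+\sigma-\sL)z_+=\sB G_\sigma h_++g_+,\qquad h_+=\sC z_+-\sD G_\sigma h_++g'_+,\qquad\|g_+\|_*+\|g'_+\|\lesssim\delta .
\end{equation}
The number of quanta, integrated in time, is the real quantity
\[
\mathcal N=\iota\int\Omega(z_+,z_+)\,dt .
\]

\begin{lemma}\label{l:num}
$\|\Gamma z_+\|^2\lesssim\sigma^{-1}\delta(\|z\|+\delta)$.
\end{lemma}

\proof Write $\mathcal E$ for any quantity which is $O(\delta(\|z\|+\delta))$.

\medskip\noindent{\em Step 1: the number is coercive.}
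Put $\tilde z=\Gamma z_+$, and apply $\Gamma$ to \eqref{plus}. By lemmas \ref{l:G}(a) and \ref{l:cut}(b),
\begin{equation}\label{Gh}
\|\Gamma h_+\|\le Ce\|\tilde z\|+O(\delta),
\end{equation}
and $(\partial_t+\sigma-\sL)\tilde z=\tilde g$ with $\|\tilde g\|_*\le(Ce^2+O(\ep))\|\tilde z\|+O(\delta)$. Since $\lambda\Gamma^2=1$ on the
spectrum of $z_+$,
\[
\mathcal N=\int\Omega(\partial_t\tilde z,\tilde z)\,dt=\int H(\tilde z,\tilde z)\,dt+\operatorname{Re}\int\Omega(\tilde g,\tilde z)\,dt .
\]
Lemma \ref{l:coer} now gives
\begin{equation}\label{Ncoer}
\|\tilde z\|^2\le C\mathcal N+O(\delta^2).
\end{equation}

\medskip\noindent{\em Step 2: the balance law.}
Pair the first equation of \eqref{plus} with $z_+$ using $\Omega$, integrate in $t$, and take imaginary parts. The terms
$\int\Omega(\partial_tz_+,z_+)$ and $\int H(z_+,z_+)$ are real and drop out. This is the point at which the time dependence of the
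coefficients causes no loss. Use \eqref{ham}, the second equation of \eqref{plus}, and the fact that $(a,\sD a)$ is real. We get
\[
\sigma\mathcal N=-\operatorname{Im}(G_\sigma h_+,h_+)+\mathcal E .
\]
By lemma \ref{l:G}(a), replacing $G_\sigma$ by $G$ here costs at most $C\sigma\|\Gamma h_+\|^2$.

\medskip\noindent{\em Step 3: a conserved current.}
Linearizing the identity \eqref{div} gives
\begin{equation}\label{cons}
(\partial_t+\sigma)h^0+\nabla\cdot(\vec h-uh^0)=\mathfrak d:=\bigl(\sC(g-Yc)\bigr)_0+e\langle i\cR_1,w\rangle+e\langle iv,\cR_2\rangle .
\end{equation}
The residual is negligible, so $\|\mathfrak d\|\lesssim\delta$. Define a current $h'$ by
\[
h'^0=h_+^0+\partial_t^{-1}(\sigma h_+^0-\chi_+\mathfrak d),\qquad\vec h'-uh'^0=\chi_+(\vec h-uh^0).
\]
Both of these functions have spectrum in $[\lambda_0,\infty)$, and $\dv h'=0$ exactly. By \eqref{low} and lemma \ref{l:cut},
$\|[u,\chi_+]h^0\|\lesssim\delta$. So $h'-h_+$ is the sum of $\sigma(1,u)\partial_t^{-1}h^0_+$ and a term of norm $O(\delta)$. Using lemma
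\ref{l:G}(a) once more, we obtain
\begin{equation}\label{Nbal}
\sigma\mathcal N\le-\operatorname{Im}(Gh',h')+C\sigma\|\Gamma h_+\|^2+\mathcal E .
\end{equation}

\medskip\noindent{\em Step 4: radiation lowers the number.}
We claim that $-\operatorname{Im}(Gh',h')\lesssim\eta\|h'\|^2$. By density we may take $\vec h'-uh'^0$ to be a Schwartz function
supported in $|y|\le2R$, with spectrum in $[\lambda_0/2,\infty)$, and determine $h'^0$ from $\dv h'=0$. Let $\hat h'(k_0,k)$ be the
Fourier transform in the inertial coordinates $(t,x)$. The symbol of $G$ is $(|k|^2+(\iota k_0+0)^2)^{-1}$. So, with an absolute
constant $c_0>0$,
\[
-\operatorname{Im}(Gh',h')=c_0\sum_\pm\pm\int\Bigl(|\hat h'^0|^2-\sum_l|\hat h'^l|^2\Bigr)(\pm|k|,k)\,\frac{dk}{|k|}.
\]
On the light cone, conservation implies $|\hat h'^0|^2\le\sum_l|\hat h'^l|^2$. So the term with the upper sign is not positive.

For the lower sign, express $h'$ through the Fourier transforms in $(t,y)$ of $h'^0$ and $\vec h'-uh'^0$. Then
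$\hat h'(-|k|,k)$ is an integral over $\lambda\ge\lambda_0/2$ of these transforms, multiplied by oscillatory integrals
\[
I(\lambda,k)=\int\varrho(t)\exp\bigl(\iota(\lambda t+|k|t-k\cdot\xi(t))\bigr)dt,\qquad\varrho\in\{1,u^1,u^2,u^3\}.
\]
The phase has derivative at least $\lambda+(1-\bar u_1)|k|$. The velocity $u$ is slow, and it is constant outside $[0,T']$. After
one integration by parts the integrand is supported in $[0,T']$, and after $n$ of them we find
$|I|\lesssim T'\ep^n(\lambda+|k|)^{-n}$. By the Cauchy--Schwarz inequality in $\lambda$ and $y$, the term with the lower sign is a
negligible multiple of $\|h'\|^2$. This proves the claim.

\medskip
Combining the claim with \eqref{Gh}, \eqref{Ncoer} and \eqref{Nbal}, we obtain
$\sigma\|\tilde z\|^2\le Ce^2\sigma\|\tilde z\|^2+\mathcal E$. For small $e$ the lemma follows. \myqed

Since $z$ is real, its negative frequency part is the conjugate of $z_+$. With \eqref{low} this gives
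\begin{equation}\label{half}
\|\Gamma z\|^2\lesssim\sigma^{-1}\delta(\|z\|+\delta).
\end{equation}

\subsection{Completion of the proof of proposition \ref{p:apriori}}

It remains to recover the half derivative lost in \eqref{half}. Let $a=G_\sigma h$. As in \eqref{Gh},
$\|\Gamma h\|\lesssim\|\Gamma z\|$, so $\|a\|_*\lesssim\|\Gamma z\|$ by lemma \ref{l:G}(a). The equation for $\partial_tv$ then gives
\[
\|v\|_{L^2L^2}\lesssim\|\Gamma v\|_{L^2L^2}+\|\Gamma\partial_tv\|_{L^2L^2}\lesssim\|\Gamma z\|+\delta .
\]
Put $w'=w+iea_0U$, and write $g-Yc=(g_1,g_2)$. By \eqref{cons} we have $\dv a+\sigma a_0=G_\sigma\mathfrak d$. So the first equation
of the system becomes
\begin{align*}
(D_0+\sigma)v&=w'+g_1,\\
(D_0+\sigma)w'&=D_kD_kv-\V''(U)v+ie\bigl((G_\sigma\mathfrak d)U+a_0(\Pi+D_0U)-2a_kD_kU\bigr)+g_2 .
\end{align*}
No derivative of $a$ appears. The energy identity for $\|w'\|_{L^2}^2+\sum_k\|D_kv\|_{L^2}^2+\|v\|_{L^2}^2$, in which the
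curvature $dB$ multiplies only $v$, gives
\[
\sigma\|z\|\lesssim\|v\|_{L^2L^2}+\|a\|_*+\delta\lesssim\|\Gamma z\|+\delta .
\]
With \eqref{half} we obtain $\sigma^3\|z\|^2\lesssim\delta(\|z\|+\delta)$. Hence
\[
\|z\|\lesssim\sigma^{-3}\delta\le\ep^{-3K}\kappa^{-2}\|g\|+\ep^2\|z\| .
\]
This proves the bound for $z$. It also gives $\eta\|z\|\lesssim\ep\|g\|$, so the bounds for $c$ follow from \eqref{cb}. \myqed

\section{Radiation damping: proof of theorem \ref{t:damp}}

We apply theorems \ref{t:stab} and \ref{t:LL}, with an absolute constant $K$ to be chosen in \S\ref{s:late}. Put
$t_1=\ep^{-5/2}$ and $t_2=\ep^{-K}$. For $t\le T_*$ we have $q^{-1}\int\vec J=\dot\xi+O(\ep)$.

\subsection{The spiral}

Up to time $1/\ep$, \eqref{LL} and Gronwall's inequality show that $(\ep\xi,\dot\xi)$ is within $O(\ep)$ of the Lorentz trajectory.
After that, put $\sw=\su^1+i\su^2$. As long as $\xi$ stays where the field is constant, \eqref{LL} reads
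\[
\gamma\dot\sw=\bigl(i\omega_c-\beta(1+|\sw|^2)\bigr)\sw+O(\ep^3),\qquad\gamma\dot\su^3=-\beta|\sw|^2\su^3+O(\ep^3),
\]
where $|\omega_c|=|qF^\ext_{12}|/M$ is of order $\ep$. For $t\le t_1$ the second equation gives $\su^3=O(\ep^{1/2})$. The first then gives
\[
\frac d{dt}|\sw|=-\beta|\sw|\sqrt{1+|\sw|^2}+O(\ep^3).
\]
This equation contracts at rate at least $\beta$. So $|\sw|=1/\sinh(\beta_0+\beta t)+O(\ep)$, and
\begin{equation}\label{speed}
|\dot\xi|=\sech(\beta_0+\beta t)+O(\ep^{1/2}).
\end{equation}
The centre of gyration $\mathsf g=\xi^1+i\xi^2+i\sw/\omega_c$ satisfies
\[
\dot{\mathsf g}=-\beta\omega_c^{-2}\frac d{dt}\bigl[(1+|\sw|^2)\sw\bigr]+O(\ep^2).
\]
So $\ep\mathsf g$ moves by only $O(\ep^{1/2})$ up to time $t_1$. By (MAG) and continuity, $\xi$ stays where the field is constant,
$T_*>t_1$, and \eqref{speed} holds on $[1/\ep,t_1]$. It remains to prove \eqref{rest}, which also implies \eqref{sync} for $t\ge t_1$.

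\subsection{Removing the emitted radiation}

The divergence of $j$ is negligible, and it vanishes for $t\le0$. We make $j$ exactly conserved by a negligible correction
supported in $|y|\le2R$. First we add a multiple of a fixed bump function times $(1,u)$, to keep the total charge constant.
Then we solve a divergence equation with compact support for the spatial part.

Now multiply the spatial part by $\zeta(t_1-t)$, and let the density be determined by conservation. Call the result $j^\sharp$. For
$t\ge t_1$ it is a static charge distribution; let $F^{\rm st}$ be its Coulomb field. Since $\dot\xi=O(\ep^{1/2})$ near $t_1$, we have
$\int_{-\infty}^{t_1}\|j-j^\sharp\|_{L^2}\,dt=O(\ep^{1/2})$. For $t\ge t_1$,
\[
F^\sharp=dGj^\sharp-F^{\rm st}
\]
is a free Maxwell field. By Huygens' principle it vanishes for $|x-\xi(t_1)|\le t-t_1-CR$. Define
\[
\widetilde{\mathcal E}(t)=\int\tfrac12\sum_\mu|\D_\mu\phi|^2+\V(\phi)+\tfrac12|F-F^\sharp|^2,
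\]
where $|F|^2$ is the sum of the squares of the electric and magnetic fields. The external electric field vanishes for $t\ge1/\ep$. So
\begin{equation}\label{work}
\frac{d\widetilde{\mathcal E}}{dt}=\int\vec J\cdot\vec E^\sharp\,dx ,
\end{equation}
where $\vec E^\sharp$ is the electric part of $F^\sharp$. By theorem \ref{t:stab} and the energy inequality for $\Box$, the field
$(F-F^\sharp)(t_1)$ is within $o(1)$ in $L^2$ of the field of the soliton at rest. Hence $\widetilde{\mathcal E}(t_1)=M+o(1)$.

The total energy, defined in the same way without $F^\sharp$, grows at a relative rate $O(\ep)$ for $t\le1/\ep$ and is constant afterwards.
It is therefore $O(1)$, and so is $\|F^\sharp\|_{L^2}$.

Let $t_1\le t\le T_*$. Replacing $J$ by $j$ changes the time integral of \eqref{work} by $O(\ep^K)$. The supports of $j$ and $F^\sharp$ meet
only for a time $O(R)$, and during that time $\|\vec j\|_{L^2}=O(\ep^{1/2})$. Thus $\widetilde{\mathcal E}=M+o(1)$ on $[t_1,T_*]$.

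The field $F-F^\sharp$ satisfies Gauss's law, and the total charge is $q+o(1)$. So lemma \ref{l:var} and continuity in $t$ give
\eqref{rest} on $[t_1,T_*]$. In particular $\dot\xi=o(1)$ there, and therefore $T_*=t_2$.

\subsection{All later times}\label{s:late}

For $t\ge t_2$ the field $F^\sharp$ vanishes if $|x|\le t-\ep^{-3}$. If $|x|\ge t+\ep^{-3}$, it is the difference of the fields of two charges in
uniform motion, so it is $O(t^{-2})$. In the remaining shell only a part of $j^\sharp$ of space-time diameter $O(\ep^{-3})$ contributes,
and we expand the retarded integral in powers of $1/|x|$. The term of order $1/|x|$ in the electric field is orthogonal to $x$, because
$j^\sharp$ is conserved. Thus, for an absolute constant $n$,
\[
\vec E^\sharp=\vec E^\perp+O(\ep^{-n}t^{-2}),\qquad\vec E^\perp\cdot x=0,\qquad|\vec E^\perp|\lesssim\ep^{-n}t^{-1},
\]
with $\vec E^\perp$ supported in $\bigl|t-|x|\bigr|\le\ep^{-3}$.

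By (H2) the total energy bounds $\|\vec J(t)\|_{L^1}$. It also bounds the energy flux through each outgoing cone $t-|x|={\rm const}$, in the
region $t\ge t_2$. That flux controls $|\phi|^2$ and the squares of the angular components of $\D\phi$. So it controls the integral over the
cone of the components of $\vec J$ orthogonal to $x$. Integrating over the cones which fill the shell, we get
\[
\int_{t_2}^\infty\!\!\int|\vec J\cdot\vec E^\sharp|\,dx\,dt\lesssim\ep^{-n-3}/t_2 .
\]
Take $K=n+4$. Then $\widetilde{\mathcal E}(t)=M+o(1)$ uniformly for $t\ge t_1$. Lemma \ref{l:var} and continuity give \eqref{rest}. \myqed

\appendix
\section{Appendices}

\subsection{The retarded potential in moving coordinates}

In the coordinates $(t,y)$ of an admissible curve,
\[
G_\sigma h(t)=\int_0^\infty\exp(-\sigma r)\,\mathsf S(t,r)\,h(t-r)\,dr ,
\]
where $\mathsf S(t,r)$ is $\sin(r|\nabla|)/|\nabla|$ composed with translation by $\xi(t)-\xi(t-r)$. For uniform motion we write
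$\mathsf S_p(r)$, so that $G_p(s)=\int_0^\infty\exp(-sr)\mathsf S_p(r)\,dr$. A change of variables gives the Li\'enard--Wiechert form
\begin{equation}\label{LW}
Gh(t,y)=\int\frac{h(t-r,\,y-y')}{4\pi r\,(1-n\cdot u(t-r))}\,dy' ,
\end{equation}
where $r=r(t,y')>0$ and the unit vector $n$ are defined by $rn=y'+\xi(t)-\xi(t-r)$.

\begin{lemma}\label{l:G}
\begin{itemize}
\item[(a)] $\|\mathsf S(t,r)\|_{\cJ\to\cJ^*}\le C\langle r\rangle^{-9}$. For $\sigma\ge0$, the operators $G_\sigma$ and $\partial_\sigma G_\sigma$, and
their compositions with $\partial_t$ and $\nabla$, map $L^2\cJ$ to $L^2\cJ^*$ with norm at most $C$. Moreover
\[
\|\Gamma^{-1}G_\sigma h\|_{L^2\cJ^*}+\|\Gamma^{-1}\partial_\sigma G_\sigma h\|_{L^2\cJ^*}\le C\|\Gamma h\|_{L^2\cJ}.
\]
\item[(b)] $\|\mathsf S(t,r)-\mathsf S_{p(t_0)}(r)\|_{\cJ\to\cJ^*}\lesssim\ep(r+|t-t_0|)\langle r\rangle^{-9}$.
\item[(c)] The functions $n$, $r/|y'|$ and $\partial_tr$ are slow, uniformly in $y'$. For the current $j$ of proposition \ref{p:app}, $Gj$ and its
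$y$-derivatives are slow, uniformly in $y$, and $Gj-A_{p(t)}=O(\ep)$.
\end{itemize}
\end{lemma}

\proof (a) On $L^2$, the operator $\sin(r|\nabla|)/|\nabla|$ has norm at most $r$, and its derivatives in $r$ and $y$ have norm at most $1$. By
Huygens' principle, the kernels of the translated operators are supported where $|y|+|y'|\ge(1-\bar u_1)r$. So the weights gain a factor
$\langle r\rangle^{-10}$. This proves the $L^2$ bounds, since $\partial_0$ acts on the integral by differentiating
$\exp(-\sigma r)\sin(r|\nabla|)/|\nabla|$ in $r$. The adjoint operators have the same form for the time reversed curve. Hence $G_\sigma$ and
$\partial_\sigma G_\sigma$ map $L^2_t$ to $H^1_t$ and $H_t^{-1}$ to $L^2_t$. Interpolation gives the last estimate.

(b) The two translations differ by $O(\ep r(r+|t-t_0|))$. Use the mean value theorem and the bound for the $y$-derivative. The intermediate
translations have length at most $\bar u_1r$, so the weights gain the same factor as before.

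(c) Put $\Upsilon=\int_0^1\dot u(t-\vartheta r)\,d\vartheta$. Differentiating the definition of $r$ and $n$ gives
\[
\partial_tr=\frac{n\cdot(u(t)-u(t-r))}{1-n\cdot u(t-r)},\qquad
\partial_t\log r=\frac{n\cdot\Upsilon}{1-n\cdot u(t-r)},\qquad
\partial_tn=\Upsilon+\bigl(u(t-r)-n\bigr)\partial_t\log r .
\]
The first assertion follows by induction on the number of derivatives. By \eqref{LW} it implies the second. Finally, $n$, $r/|y'|$ and $u(t-r)$
differ from their values for uniform motion with velocity $u(t)$ by $O(\ep|y'|)$, and $j(t-r)-j_{p(t)}=O(\ep\langle r\rangle)$ in Schwartz space.
Inserting this in \eqref{LW} gives the last assertion. \myqed

\subsection{Frequency cutoffs}

By a cutoff we mean here a smooth function of $\lambda$ which is independent of $\ep$ and constant near $+\infty$ and near $-\infty$. We regard
$\cP$, defined in \eqref{sys}, as a map from $L^2(\cH\times\cJ)$ to $L^2(\cH^*\times\cJ)$, apart from the term $\partial_t$. It acts on currents
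supported in $|y|\le R$.

\begin{lemma}\label{l:cut}
\begin{itemize}
\item[(a)] If $\chi$ is a cutoff, then $[\cP,\chi]=O(\ep^{1/2})$. If the cutoffs $\chi$ and $\chi'$ have disjoint supports, then $\chi\cP\chi'$ is
negligible. The same holds for multiplication by a slow function.
\item[(b)] $\Gamma\sL\Gamma^{-1}-\sL$ is $O(\ep)$ as a map $L^2\cH\to L^2\cH^*$. The conjugates by $\Gamma$ of $\sB:L^2\cJ^*\to L^2\cH^*$ and of
$\sC:L^2\cH\to L^2\cJ$ have norm at most $Ce$. That of $\sD:L^2\cJ^*\to L^2\cJ$ has norm at most $Ce^2$.
\end{itemize}
\end{lemma}

\proof In the variable $\ep t$, a function of $\lambda$ is a semiclassical Fourier multiplier with parameter $\ep$. We use the composition and
change of variables theorems of the semiclassical calculus \cite[Chapters 4 and 9]{Zworski}. To any fixed order these need only finitely many
derivatives.

Let $\varrho$ be a function such that $\ep^{-1}\partial_t\varrho$ is slow. The composition theorem shows that $[\varrho,\chi]$ and
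$\Gamma\varrho\Gamma^{-1}-\varrho$ are $O(\ep)$ on $L^2$, and that $\chi\varrho\chi'$ is negligible. These bounds involve only derivatives of $\varrho$.
Applied at each fixed $y$, they cover all the local operators, and also $D_k$, by proposition \ref{p:app}(b). The polynomial bound on $B_k$
ensures that negligible terms remain negligible under composition. The operator $\cK(\partial_t+\sigma)$ commutes with the cutoffs.

It remains to treat $G_\sigma$ between functions supported in $|y|\le R$. By \eqref{LW} it is an integral over $|y'|\le2R$ of translations in $y$
composed with operators $h\mapsto\varrho(t)h(t-r(t))$. Here $|y'|\varrho$ is slow, and the integral of $1/|y'|$ is $O(R^2)$. By lemma \ref{l:G}(c), in
the variable $\ep t$ the map $t\mapsto t-r(t)$ is a diffeomorphism within $O(\ep R)$ of the identity, together with its derivatives. Conjugating
$\chi$ by this map gives an operator with leading symbol $\chi((1+O(\ep R))\lambda)$, and all further terms of the expansion are supported where
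this symbol is not locally constant. So $\chi G_\sigma\chi'$ is negligible, and $[G_\sigma,\chi]=O(\ep R^3)$. \myqed

\subsection{A variational bound}

\begin{lemma}\label{l:var}
Assume the hypotheses of theorem \ref{t:damp}, and fix a small $e$. There are $c_2,\delta_2>0$ with the following property. Let
$(\phi,\pi,\vec\A,\vec E)$ have finite energy, satisfy $\nabla\cdot\vec E=e\langle i\phi,\pi\rangle$, and have total charge $q'$ with $|q'-q|\le1$.
Suppose that $\operatorname{dist}:=\inf_{x_0}\||\phi|-f(\cdot-x_0)\|_{H^1}\le\delta_2$. Then
\[
\int\tfrac12\Bigl(|\pi|^2+\sum_k|\D_k\phi|^2+|\vec E|^2\Bigr)+\V(\phi)\ \ge\ M+c_2\bigl(\operatorname{dist}^2+\|\vec J\|_{L^1}^2\bigr)-O(|q'-q|).
\]
\end{lemma}

\proof Put $\rho=|\phi|$, $Q=q/e$ and $I(\rho)=\min_{\Phi\in\dot H^1}\int(1-e\Phi)^2\rho^2+|\nabla\Phi|^2$. By Gauss's law,
\[
q'/e=\int\langle i(1-e\Phi)\phi,\pi\rangle-\nabla\Phi\cdot\vec E
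\]
for every $\Phi$. So $\|\pi\|_{L^2}^2+\|\vec E\|_{L^2}^2\ge(q'/e)^2/I(\rho)$. Also $|\vec J|^2=e^2\rho^2(\sum_k|\D_k\phi|^2-|\nabla\rho|^2)$. It therefore
suffices to show that
\[
E_Q(\rho)=\int\tfrac12|\nabla\rho|^2+\V(\rho)\;+\;\frac{Q^2}{2I(\rho)}
\]
is at least $M+c_2\operatorname{dist}^2$. This functional is translation invariant, and it is $C^2$ near $f$ in $H^1$, by (H2). At $\rho=f$ the
minimizer is $\Phi=\alpha/\omega_0$, and $I=Q/\omega_0$. So, by \eqref{prof}, $f$ is a critical point with $E_Q(f)=M$.

At $e=0$ the Hessian of $E_Q$ at $f$ is
\[
\langle L_+v,v\rangle_{L^2}+4\omega_0^2\langle f,v\rangle_{L^2}^2/\|f\|_{L^2}^2 .
\]
This equals $H_p^\circ(z,z)$ for $u=0$ and $z=\bigl(v,\ i\omega_0(v-2\langle f,v\rangle_{L^2}f/\|f\|_{L^2}^2)\bigr)$. Such a $z$ is $\Omega$-orthogonal to
$X^\circ$ and $Y^\circ$ precisely when $v$ is orthogonal to the three functions $2\omega_0^2y^kf-\partial_kf$. These conditions are transverse to
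translations, since $\langle2\omega_0^2y^kf-\partial_kf,\partial_kf\rangle_{L^2}<0$. By (POS) the Hessian is coercive on this subspace, and this
persists for small $e$. Choose the translation so that $\rho-f$ lies in the subspace, and apply Taylor's formula. \myqed

\end{document}
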